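# Planar sandpile avalanches decay faster than any power of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add a grain to the stationary Abelian sandpile on $\mathbb Z^2$. We prove that the avalanche reaches distance $r$ with probability at most $C\exp(-c\sqrt{\log r})$. The best previous bound was a negative power of $\log r$. The proof constructs almost conserved quantities for the sequence of waves of an avalanche. They are built from "diodes", a one-way variant of minimal configurations.

## 1. Introduction

In the Abelian sandpile on a finite set $V\subset\mathbb Z^2$, a site with at least four grains topples by sending one grain to each neighbour. Grains leaving $V$ are lost. The stationary law $\nu_V$ under random additions is uniform on recurrent configurations [D], and it converges to a law $\nu$ as $V\uparrow\mathbb Z^2$ [AJ, JW]. Add a grain at the origin. Let $R$ be the largest sup-distance from the origin to a toppled site, and let $S$ be the total number of topplings.

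Bak, Tang and Wiesenfeld [BTW] introduced the model because its avalanches appeared to follow power laws. The exponents are known for $d\ge5$ [H] and have been announced for $d=3$ [LLS]. In the plane, even the finiteness of avalanches was long open. It is the main case of Open Question 1 of Járai and Werning [JW]. The best known bounds are
$$r^{-3/4+o(1)}\le \nu(R>r)\le C(\log r)^{-a}$$
for some $a>0$. The lower bound is due to Bhupatiraju, Hanson and Járai [BHJ]. The upper bound, which settled finiteness, is due to Bou-Rabee [B]. These bounds leave open whether the tail is merely logarithmic. We prove that it is not.

**Theorem 1.** There are $c,C>0$ such that for all $r,t\ge2$,
$$\nu(R>r)\le Ce^{-c\sqrt{\log r}},\qquad \nu(S>t)\le Ce^{-c\sqrt{\log t}}.$$

**Corollary 2.** Add a grain at a uniform site of the stationary sandpile in an $M\times M$ box. The probability that any grain is lost is at most $Ce^{-c\sqrt{\log M}}$. Moreover $E[S^2]\ge cM^4e^{c\sqrt{\log M}}$, whereas $E[S]\asymp M^2$.

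We do not prove a power-law upper bound. The prediction of [PKI] is $r^{-1/2}$, and any positive exponent remains open.

**Method.** An avalanche is a sequence of waves [IKP], and the expected number of waves is only logarithmic in the size of the box. So it suffices to show that a large avalanche needs very many waves. The argument of [B] compares two consecutive waves. Ours does not use it, and controls $e^{c\sqrt{\log r}}$ consecutive waves.

Before the avalanche, the spanning tree associated with the sandpile points away from the origin. During a large wave it points towards the origin. We find a local pattern of heights whose frequency detects this orientation (§4). An exact orthogonality relation shows that one wave changes this frequency very little (§7). The use of almost conserved quantities is in the spirit of Mazur [M]. The raw frequency is too noisy, and §§5–6 remove its small-scale noise while preserving the exact relations.

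**Conventions.** We write $\|\cdot\|$ for the sup norm, $B(x,\rho)$ for its closed lattice ball, and $B(\rho)=B(0,\rho)$. A site of a set is *interior* if its four neighbours are in the set. The other sites form the *inner boundary*. Constants $c,C>0$ may change from line to line.

## 2. Thresholds and arrows

A *domain* is a finite set $D\subset\mathbb Z^2$ in which some of the edges leaving $D$ are declared *sink edges*, at least one for each component. The other edges leaving $D$ are deleted. The domain is *wired* if none is deleted. The *depth* of a site or set is its sup-distance from $\mathbb Z^2\setminus D$.

A configuration gives each site a *rule*. A rule is either a *threshold* $k\in\{1,2,3,4\}$ or an *arrow*, meaning one of the four edges at the site. An edge at $v$ is *lit* if it is a sink edge or its other end is burnt. The site $v$ may burn when at least $k$ of its edges are lit, or when its arrow is lit, respectively. The final burnt set does not depend on the order of burning. A configuration is *recurrent* if every site burns.

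On a wired domain, with $k=4-\text{height}$, this is Dhar's test for recurrence [D]. On any domain, let $\nu_D$ be uniform on recurrent threshold configurations, with expectation $E_D$. Recurrent arrow configurations are spanning trees directed to the sink. We write $\hat E_D$ for expectation under the uniform such tree. The *past* of a set consists of the sites whose path to the sink meets it.

The next lemma underlies the burning bijection [MD2]. In this form it is the threshold/live-edge equivalence of [KKT].

**Lemma 3 (exchange).** Suppose an adaptive procedure asks questions of the form "is the rule at $v$ satisfied by the edge set $\Sigma$?", and that for each $v$ the sets asked about increase. The number of configurations producing a given list of answers does not change if, at any site, the four thresholds are replaced by the four arrows.

*Proof.* At $v$, let $\Sigma$ be the largest set with answer no, or the empty set if there is none. Let $\Sigma'$ be the smallest set with answer yes, or all four edges if there is none. Exactly $|\Sigma'|-|\Sigma|$ thresholds are consistent with the answers, and equally many arrows. ∎

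The following is the two-phase burning of [JW].

**Lemma 4 (splitting).** Burn a sample of $\nu_D$ as far as possible inside a set $U$. The burnt set $D'$ has the law of the set of sites whose tree path stays in $U$. Given $D'$, the configurations on $D'$ and $D''=D\setminus D'$ are independent, with laws $\nu_{D'}$ and $\nu_{D''}$, under these conventions:

- $D'$ keeps its own sink edges.
- The lit edges at sites of $D''\setminus U$ are the sink edges of $D''$.
- The lit edges at sites of $D''\cap U$ are deleted, and their number is subtracted from the threshold.

*Proof.* The first claim is Lemma 3. A configuration is recurrent with burnt set $D'$ exactly when three conditions hold: $D'$ burns by itself, no site of $D''\cap U$ can then burn, and $D''$ burns once the restriction is lifted. The first condition concerns only $D'$. The other two say that the shifted configuration on $D''$ is recurrent. ∎

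### Responses

Consider a configuration on a finite set $Q$. For a set $\Sigma$ of outer neighbours of $Q$, declare $\Sigma$ burnt and burn $Q$ as far as possible. If $Q$ does not burn completely when $\Sigma$ contains all outer neighbours, put $\Theta_Q=\dagger$. Otherwise let $\Theta_Q$ be the map sending $\Sigma$ to the burnt part of the inner boundary. We call $\Theta_Q$ the *response*.

A *test event* is an event of the form
$$\{\Theta_Q\ne\dagger,\ \Theta_Q(\Sigma_i)=I_i\text{ for }1\le i\le m\},\qquad \Sigma_1\subset\dots\subset\Sigma_m .$$
For a function $f$ of the thresholds on $Q$ and a function $\hat f$ of the arrows on $Q$, write $f\simeq\hat f$ if their sums over every test event agree.

Suppose $Q$ has depth at least 2, and fix the rules outside $Q$. We can run the burning by alternately burning outside $Q$ and evaluating $\Theta_Q$, and the sets at which we evaluate it increase. Hence:

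> **(R)** For fixed rules outside $Q$, recurrence is a disjoint union of test events. This remains true if we first light only some of the sink edges, and also specify which sites outside the interior of $Q$ burn in that first stage.

In the same way, if $Q\subset Q'$ and the rules on $Q'\setminus Q$ are fixed, each test event of $Q'$ is a disjoint union of test events of $Q$.

Let $\bar f$ be the average of $f$ over all threshold configurations on $Q$ with the same response. By (R), in every domain in which $Q$ has depth at least 2,
$$\bar f=E_D[f\mid \Theta_Q,\ \text{thresholds off }Q].\tag{1}$$

**Lemma 5.** We have $1\simeq1$. If $f\simeq\hat f$ on $Q$, then $\bar f\simeq\hat f$, and $E_Df=\hat E_D\hat f$ when $Q$ has depth at least 2. If also $g\simeq\hat g$ on a disjoint set, then $fg\simeq\hat f\hat g$ on the union.

*Proof.* The first claim is Lemma 3. The second holds because test events depend only on the response. For the third, use (R) to replace $f$ by $\hat f$, and then Lemma 3 outside $Q$. For the fourth, replace one factor at a time. ∎

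## 3. Estimates for spanning trees

### 3.1 The Green function

Let $G$ be the inverse of the graph Laplacian of $D$, with value zero at the sink. Let
$$a(x)=\tfrac1{2\pi}\log|x|+\text{const}+O(|x|^{-2})$$
be the potential kernel of $\mathbb Z^2$. Put $H(u,v)=G(u,v)+a(u-v)$. This function is symmetric, and harmonic in each variable at interior sites. Write $d(u)$ for the depth of $u$, and $\nabla_1,\nabla_2$ for discrete gradients in the two variables. We use the standard Harnack inequality and difference estimates [LL, §6.3].

**Lemma 6.** (a) For sites of depth larger than a constant,
$$|\nabla_1H(u,v)|\le \frac C{d(u)},\qquad |\nabla_1^2H(u,v)|\le \frac C{d(u)^2},\qquad |\nabla_1\nabla_2H(u,v)|\le \frac C{d(u)d(v)}.$$

(b) Suppose $\|u\|\ge\Lambda$ and $D$ contains the annulus $\|u\|/\Lambda\le\|x\|\le\Lambda\|u\|$. Suppose the sink edges all lie on its inner side (put $\iota=1$) or all on its outer side (put $\iota=0$). Then, uniformly as $\Lambda\to\infty$,
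$$\nabla_1H(u,u)=\iota\,\frac{u}{2\pi|u|^2}+o(1/|u|).$$
If $v$ lies on the same side as the sink edges, then $\nabla_1G(u,v)=o(1/|u|)$.

*Proof.* (a) Put $d=d(v)$. Let $m$ be the maximum of $G(\cdot,v)$ over $\|x-v\|\ge d/8$. It is attained at distance $\lceil d/8\rceil$. On $d/8\le\|x-v\|\le d$, the function $a(x-v)$ is constant up to $O(1)$. The maximum principle for $H(\cdot,v)$ therefore gives a point at distance $\lfloor d/2\rfloor$ where $G\ge m-C$. Harnack's inequality for $m-G$ extends this to every point at that distance.

So $H(\cdot,v)$ has bounded oscillation on $B(v,d/2)$. This gives the first bound when $\|u-v\|\le d(u)/4$. For all other $v$, apply the maximum principle to $v\mapsto\nabla_1G(u,v)$. The other two bounds follow from the difference estimates.

(b) On the annulus with $\Lambda/2$ in place of $\Lambda$, the functions $H(\cdot,u)$ and $G(\cdot,v)$ are harmonic, with gradients $O(1/|x|)$. Their outward fluxes through a circuit around the origin are $\iota$ and $0$.

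Rescale by $|u|$. Along a subsequence, the discrete gradients converge locally uniformly to the gradient of a harmonic function $h$ on $\mathbb C\setminus\{0\}$. The function $z\,\partial_zh$ is bounded and holomorphic, hence constant. So $h=\frac{\text{flux}}{2\pi}\log|z|+\text{const}$. ∎

### 3.2 Geometry of the tree

Let $\mathcal U$ be the uniform spanning tree of $\mathbb Z^2$. In (T1) and (T2), consider any finite connected graph that coincides with $\mathbb Z^2$ on $B(x,\rho')$, and let $1\le\rho\le\rho'$.

**(T1)** On $B(x,\rho)$, the law of its uniform spanning tree is within $C(\rho/\rho')^2$ of that of $\mathcal U$ in total variation. The same holds for $\mathcal U$ conditioned on finitely many edges outside $B(x,\rho')$.

Indeed, all these laws lie stochastically between the wired and free trees of $B(x,\rho')$ [LP, Ch. 10]. Edge probabilities are effective resistances. By Lemma 6(a), their wired and free values differ by $O(\rho'^{-2})$ in $B(x,\rho'/2)$.

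**(T2)** With probability at least $1-C(\rho/\rho')^c$, both of the following hold:

- (i) Any two sites of $B(x,\rho)$ are joined by a tree path inside $B(x,\rho')$.
- (ii) No tree path with both ends outside $B(x,\rho')$ meets $B(x,\rho)$.

For $\mathcal U$, (i) follows from the comparison of intrinsic and Euclidean balls in [BM, Theorem 1.1 and Lemma 2.1]. Statement (ii) follows from (i) for the dual tree, which has the same law. Both transfer to other graphs by (T1), using the intermediate radius $\sqrt{\rho\rho'}$. In a domain, (ii) implies that the past of $B(x,\rho)$ lies in $B(x,\rho')$.

Call $v$ a *$\rho$-contact* if it lies on a tree path with both ends outside $B(v,\rho)$, and some neighbour of $v$ is not joined to $v$ by a tree path inside $B(v,\rho)$.

**(T3)** For fixed $M$, the probability that $\mathcal U$ has a $\rho$-contact in $B(M\rho)$ tends to $0$ as $\rho\to\infty$.

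At a contact, the edge to that neighbour closes a cycle leaving $B(v,\rho)$. Its dual edge therefore lies on a dual tree path that extends to distance $\rho-2$ in both directions. So (T3) follows from Schramm's theorem that the trunk and dual trunk of any subsequential scaling limit are almost surely disjoint [Sch, Theorem 10.7]. The trunk is the union of the limiting tree paths with their endpoints removed.

**Lemma 7** (cf. [JW, GJ]). If a square $Q$ of side $\ell$ has depth at least $d$ in $D$, then the laws of its thresholds under $\nu_D$ and $\nu$ are within $C(\ell/d)^c$ in total variation.

*Proof.* Apply Lemma 4 with $U=D\setminus Q$. The unburnt set has the law of the past of $Q$. When it stays away from the boundary of $D$, it determines the conditional law of the thresholds on $Q$. By (T2)(ii), except with probability $C(\ell/d)^c$, the past lies within distance $\sqrt{\ell d}$ of $Q$ and is determined by the undirected tree there. Now use (T1) to compare $D$ with a large wired box. ∎

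### 3.3 Local functions of the arrows

The *cells* are the squares $y+[-8,8)^2$ with $y\in(8,8)+16\mathbb Z^2$. A *block* is a square that is a union of cells. For a function $\Phi$ of the arrows in $[-8,8)^2$, let $\Phi_y$ be its translate to the cell $y$. For a block $q$, let $\Phi_q$ be the sum of $\Phi_y$ over its cells.

For directed edges $e=(e^-,e^+)$ and $f$, put $\vec e=e^+-e^-$ and
$$Y(e,f)=G(e^-,f^-)-G(e^+,f^-).$$
These are currents of unit flows, so $|Y|\le1$. By the directed matrix-tree theorem, distinct arrows $e_1,\dots,e_p$ are all present with probability $\det(Y(e_i,e_j))$.

Fix an expansion of $\Phi$ in such indicators. Then $\hat E_D\Phi_y=p_\Phi(Y)$, where $p_\Phi$ is a linear combination of principal minors. Put $Y_0(e,f)=a(e^+-f^-)-a(e^--f^-)$. Define $m(\Phi)\in\mathbb R$ and $\mathbf b(\Phi)\in\mathbb R^2$ by
$$p_\Phi\big(Y_0(e,f)-\vec e\cdot\xi\big)=m(\Phi)+\mathbf b(\Phi)\cdot\xi+O(|\xi|^2).$$

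**Lemma 8.** Suppose $m(\Phi)=0$, and write $\mathbf b=\mathbf b(\Phi)$.

(a) $\hat E_D\Phi_y=\mathbf b\cdot\nabla_1H(y,y)+O(d(y)^{-2})$.

(b) For $y\ne y'$, we have $|\mathrm{Cov}(\Phi_y,\Phi_{y'})|\le C\max|Y(e,f)|\,\max|Y(f,e)|$, where $e$ starts in cell $y$ and $f$ starts in cell $y'$.

(c) Let $q$ be a block of side $\ell$ and depth at least $\ell/2$. Then $|\hat E_D\Phi_y\Phi_{y'}|\le C|y-y'|^{-2}$ for distinct cells of $q$, and
$$\hat E_D\Phi_q^2=\frac{|\mathbf b|^2}{4\pi\,16^4}\,\ell^2\log\ell+O(\ell^2),\qquad \hat E_D\Phi_q^4\le C\ell^4\log^2\ell .$$

*Proof.* Within one cell, Lemma 6(a) gives $Y=Y_0-\vec e\cdot\nabla_1H(y,y)+O(d(y)^{-2})$. This proves (a). For (b), use
$$\det\begin{pmatrix}A&X\\X'&A'\end{pmatrix}=\det A\det A'-\operatorname{tr}\big(\operatorname{adj}(A)X\operatorname{adj}(A')X'\big)+O(|X|^2|X'|^2).$$

For (c), put $z=y-y'$ and $\xi=z/(2\pi|z|^2)$. The diagonal blocks equal $Y_0+O(1/\ell)$. The off-diagonal entries are $\vec e\cdot\xi$ and $-\vec f\cdot\xi$, up to $O(|z|^{-2}+1/\ell)$. These leading matrices have constant rows, so the trace factors into the two directional derivatives that define $\mathbf b$. Therefore
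$$\hat E_D\Phi_y\Phi_{y'}=\frac{(\mathbf b\cdot z)^2}{4\pi^2|z|^4}+O\Big(\frac1{|z|^3}+\frac1{\ell|z|}\Big).$$
Summing gives the second moment.

For the fourth moment, consider a product of four factors $\Phi_{y_i}$. Its expectation is a polynomial in $Y$. Suppose the cell $y_i$ occurs only once. The polynomial vanishes if the rows of that cell are replaced by $Y_0$ in the diagonal block and zero elsewhere, since it then has the factor $m(\Phi)$. So the expectation is at most
$$C\prod_{i:\ y_i\text{ occurs once}}\ \sum_{j\ne i}|y_i-y_j|^{-1}$$
in absolute value.

Expand this product, draw an edge from each $i$ to its chosen $j$, and sum over positions. A repeated cell contributes $C\ell^2$. An edge outside a cycle contributes $C\ell$. A cycle of length $p$ contributes at most $(C\ell\sqrt{\log\ell})^p$, by the Hilbert–Schmidt norm of the matrix $(|y-y'|^{-1}1_{y\ne y'})$. The total is $O(\ell^4\log^2\ell)$. ∎

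## 4. Diodes

The *diode* is the following pattern of thresholds on $P=[-2,2]^2$:
$$\begin{matrix}3&3&3&3&4\\3&\mathbf1&\mathbf1&2&3\\\mathbf1&\mathbf1&\mathbf2&\mathbf1&\mathbf1\\3&3&3&3&4\\2&2&2&2&3\end{matrix}$$
The bold sites, namely the middle row together with $(-1,1)$ and $(0,1)$, form the *core*. The rest is the *casing*. The terminals are $\alpha=(-3,0)$ and $\beta=(3,0)$.

The threshold of a casing site is 4 minus the number of casing sites immediately above it or to its right. By induction from the top right, a casing site can burn only after all its other neighbours. Thus the casing is a minimal configuration in the sense of [MD1, JW]. It never helps a site outside it to burn, and it burns once everything around it has burnt.

The whole core burns if $\alpha$ burns. Fire from $\beta$ is stopped by the central threshold 2. So the diode transmits fire from $\alpha$ to $\beta$, and not in the other direction.

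The *arrow diode* is the following event. The arrows on $P$ form a fixed spanning tree of $P$ directed to $(-2,0)$, the arrow at $(-2,0)$ points to $\alpha$, and no arrow from outside points into $P$, except possibly the arrow at $\beta$.

Let $J$ be the indicator of the diode minus the indicator of its mirror image in the vertical axis. Define $\hat J$ in the same way from the arrow diode.

**Lemma 9.** On the cell $[-8,8)^2$ we have $J^p\simeq\hat J^p$ for all $p\ge1$. Moreover $m(\hat J)=0$, and $\mathbf b(\hat J)=(b_0,0)$ with $b_0\ne0$.

*Proof.* By Lemma 3, we may put arrows on the rest of the cell. Fix them. If one of them, other than the arrow at $\beta$, points into $P$, then with the diode on $P$ its site never burns, and the response is $\dagger$.

Otherwise the diode and the arrow diode have the same response. In both, $P$ affects the outside only if $\beta$ points into $P$, and then $\beta$ burns exactly when $\alpha$ does. In both, $P$ burns if its surroundings do. So the two indicators are equivalent. Each event is disjoint from its mirror image, which gives the first claim.

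Reflection gives $m(\hat J)=0$ and $\mathbf b(\hat J)=(b_0,0)$. To see that $b_0\ne0$, let $D=B(M)$ have a single sink edge, at a site $z$ of its right side. Write $Z$ for numbers of spanning trees, and $G'$ for the Green function of $D\setminus P$ with the edges to $P$ deleted. By the matrix-tree theorem, the number of trees with an arrow diode is $Z(D\setminus P)(1+G'(\beta,\beta)-G'(\alpha,\beta))$. Hence
$$\hat E_D\hat J=\frac{Z(D\setminus P)}{Z(D)}\big(G'(\beta,\beta)-G'(\alpha,\alpha)\big)=-2\,\frac{Z(D\setminus P)}{Z(D)}\,\varphi(z).$$
Here $\varphi$ is the potential of the unit current from $\beta$ to $\alpha$ in $D\setminus P$, normalised to be odd under reflection. It does not depend on $z$.

The ratio of the $Z$'s is bounded below: delete $P$ from a tree and reconnect it along the ring around $P$. On the right half we have $\varphi\ge0$, so $\varphi(\beta)\ge1/4$. The column sums of $\varphi$ are constant from column 3 onwards, because no net current crosses between those columns. So some $z$ has $\varphi(z)\ge c/M$. If $b_0$ were zero, Lemma 8(a) would give $\hat E_D\hat J=O(M^{-2})$, a contradiction. ∎

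For a block $Q$, let $J_Q$ be the sum of the translates $J_y$ over its cells. Our main observable is its response average
$$F_Q=\overline{J_Q}.$$
By Lemmas 5 and 9, $F_Q\simeq\hat J_Q$, and $J_Q$ has the same moments as $\hat J_Q$. If $Q$ has side $\ell$ and depth at least $\ell/2$, then (1) and Lemma 8 give
$$E_DF_Q^2\le C\ell^2\log\ell,\qquad E_DF_Q^4\le C\ell^4\log^2\ell.\tag{2}$$
We will improve the factor $\log\ell$. The first step shows that it comes from fluctuations inside the block.

**Lemma 10.** If the block $q$ has side $\ell$ and depth at least $\ell/2$, then
$$E_D\big[\,E_D[J_q\mid\text{thresholds off }q]^2\,\big]\le C\ell^2 .$$

*Proof.* Fix the thresholds off $q$. By (R), the inner expectation is the mean of $\hat J_q$ over the arrow configurations on $q$ that make the whole configuration recurrent. This set is a union of response classes. Apply Jensen's inequality over these classes, and then Lemma 3 off $q$. This bounds the left side by $\hat E_D[\hat E_D[\hat J_q\mid\Theta_q]^2]$.

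Let $\mathcal S$ be the union of the tree paths from all sites outside the interior of $q$. It determines $\Theta_q$, so it suffices to bound the second moment of $\hat E_D[\hat J_q\mid\mathcal S]$.

Let $\Psi$ be the sum of the horizontal components of the arrows in a cell. Then $m(\Psi)=0$ and $\mathbf b(\Psi)=(-2\cdot16^2,0)$. Subtracting a multiple of $\Psi$ from $\hat J$ leaves a function with $\mathbf b=0$, whose sum over $q$ has second moment $O(\ell^2)$. So it suffices to treat $\Psi_q$. By Lemma 8(c),
$$\hat E_D\Psi_q^2=\tfrac1\pi\ell^2\log\ell+O(\ell^2).\tag{3}$$

Given $\mathcal S$, generate the arrows on the wired domain $D'=q\setminus\mathcal S$ by Wilson's algorithm [W]. Erased loops have zero displacement, so the sum of these arrows is the sum of all random-walk steps used. The expected number of steps is $4\sum_vG_{D'}(v,v)$, and each step has horizontal variance $1/2$. By Wald's identities,
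$$\operatorname{Var}(\Psi_q\mid\mathcal S)=2\sum_{v\in D'}G_{D'}(v,v)\ge\tfrac1\pi\sum_{v\in q}\log(1+\delta_v)-C\ell^2,$$
where $\delta_v$ is the distance from $v$ to $\mathcal S$.

Let $d_v$ be the distance from $v$ to the inner boundary of $q$. By (T2)(ii), $\delta_v\le\rho$ has probability at most $C(\rho/d_v)^c$ for $1\le\rho\le d_v$. Hence $\hat E_D\log(1+\delta_v)\ge\log(1+d_v)-C$. Summing over $v$ gives
$$\hat E_D\operatorname{Var}(\Psi_q\mid\mathcal S)\ge\tfrac1\pi\ell^2\log\ell-C\ell^2.$$
Subtract this from (3). ∎

## 5. Gates

We now show that, with probability bounded below, a fixed fraction of a block can be resampled without changing its response.

Let $Q$ be a block whose side $\ell$ is a power of 2, inside a large wired box $D$. Let $U$ be the concentric square of side $3\varepsilon\ell$. For a recurrent configuration of either kind and a site $z$, define two sets:

- $\mathcal B_z$ is the set left unburnt when $z$ is never allowed to burn. In a tree it is the past of $z$.
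- $\mathcal C_z$ is the set of sites other than $z$ that burn when the fire starts from $z$ alone and only interior sites of $\mathcal B_z$ may burn.

Fires confined to the interior of a wave are used similarly in [PKI, B].

By the definition of $\mathcal B_z$, a fire started outside $\mathcal B_z$ can enter it only at $z$. Also, if $z'\in\mathcal B_z\setminus\{z\}$, then $\mathcal B_{z'}\subset\mathcal B_z\setminus\{z\}$.

Call $z$ a *gate* if $U\subset\mathcal C_z$ and $\mathcal B_z\subset Q$. Given two distinct gates, we may name them so that $z\notin\mathcal B_{z'}$. The fire from $z$ reaches $U\subset\mathcal B_{z'}$, so $z'\in\mathcal C_z$. Conversely, $z'\in\mathcal C_z$ implies $\mathcal C_{z'}\subset\mathcal C_z$. The gates are thus totally ordered, from outermost to innermost.

**Lemma 11.** There are $\theta>0$ and a negative power of two $\varepsilon$ such that a gate exists with $\nu_D$-probability at least $\theta$, for all large $\ell$ and all sufficiently large $D$.

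*Proof.* **Step 1: reduction to the tree.** The sites $z_1,\dots,z_p$ are gates, in order from outer to inner, exactly when
$$\mathcal B_{z_1}\subset Q,\qquad z_{i+1}\in\mathcal C_{z_i}\ \ (i<p),\qquad U\subset\mathcal C_{z_p}.$$
These conditions and recurrence can be checked during a single burning. First burn everything possible except $z_1$. At stage $i$ the unburnt set is $\mathcal B_{z_i}$, and we proceed as follows.

1. Burn $z_i$, and then as many interior sites of $\mathcal B_{z_i}$ as possible, except $z_{i+1}$.
2. Check whether $z_{i+1}$ is interior to $\mathcal B_{z_i}$ and could now burn. For $i=p$, check whether the interior sites just burnt include $U$.
3. Burn everything possible except $z_{i+1}$.

Stop if a check fails. The burnt set only grows, so Lemma 3 applies. The number of gates therefore has the same factorial moments, and hence the same law, for thresholds and for arrows. From now on we work with the tree.

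**Step 2: avoiding contacts at all scales.** This is a standard fractal percolation argument. Put $\rho_j=\rho_0M^j$. Call $z$ *$j$-clean* if, for every $i<j$, there is no $\rho_i$-contact in $B(z,2\rho_{i+1})$. Call $x$ *$j$-bad* if some lattice path without $j$-clean sites crosses the annulus $\rho_j\le\|z-x\|\le2\rho_j$, staying inside it. This event depends only on $B(x,5\rho_j)$. Let $p_j$ be its probability for $\mathcal U$. Then $p_0=0$.

Suppose $x$ is $(j+1)$-bad and $B(x,4\rho_{j+1})$ contains no $\rho_j$-contact. Then the crossing path has no $j$-clean site. It meets the three squares $\|z-x\|=(1+i/4)\rho_{j+1}$, $i=1,2,3$. On each square mark $O(M)$ points, spaced $\rho_j$ apart. Each square then has a $j$-bad marked point. By (T1),
$$p_{j+1}\le P\big(B(4\rho_{j+1})\text{ contains a }\rho_j\text{-contact}\big)+(CM)^3(p_j+CM^{-2})^3 .$$
Choose $M$ large, and then $\rho_0$ large using (T3). Induction gives $p_j\le M^{-2}$ for all $j$.

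**Step 3: an approximate gate.** Let $x$ be a central site of $Q$. Put $r_1=2\varepsilon\ell$, $r_2=\Lambda r_1$ and $r_3=\Lambda r_2$. Choose $j$ with $2r_3\le\rho_j<2Mr_3$. Take $\Lambda$ large, then $\varepsilon$ small, then $\ell$ and $D$ large. By Step 2 and (T1)–(T3), with probability at least $1/2$ all of the following hold:

- The sites of $B(x,r_1)$ are joined inside $B(x,r_2)$, and those of $B(x,3r_2)$ are joined inside $B(x,r_3)$.
- The past of $B(x,5Mr_3)$ lies in $Q$.
- The site $x$ is not $j$-bad, and $Q$ contains no $r_2$-contact.

Call such a tree *good*. Its path $\gamma$ from $x$ to the sink contains a $j$-clean site $z$ with $2r_3\le\|z-x\|\le4Mr_3$. We have $B(x,3r_2)\subset\mathcal B_z\subset Q$.

We claim that every site $v$ on a tree path from $U$ to $z$, with $\|v-z\|\ge2\rho_0$, is interior to $\mathcal B_z$. This is clear if $\|v-x\|\le2r_2$. Otherwise $v\in\gamma$. If $\|v-z\|\ge2r_2$, put $\rho=r_2$. If not, put $\rho=\rho_i$, where $2\rho_i\le\|v-z\|<2\rho_{i+1}$.

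In both cases $v$ is not a $\rho$-contact, while $x,z\notin B(v,\rho)$. So each neighbour of $v$ is joined to $v$ inside $B(v,\rho)$, and hence without using $z$. This proves the claim.

**Step 4: local surgery.** Take a good tree with no gate. Let $Z$ be the $\ell^1$-ball of radius $4\rho_0$ about $z$. Let $v_0$ and $z^*$ be the first and last sites of $\gamma$ in $Z$. Replace the arrows on $Z\setminus\{z^*\}$ by a spanning tree of $Z$ directed to $z^*$, in which the path from $v_0$ to $z^*$ passes only through the interior of $Z$.

The result is a spanning tree, and the new past of $z^*$ is the old past of $Z$. All paths from $U$ enter $Z$ at $v_0$. By Step 3, $z^*$ is now a gate.

Suppose a site preceding $v_0$ on $\gamma$ were a gate of the new tree. Its new past is contained in its old past, which lies in $Q$, and the paths from $U$ to it are unchanged. It would then have been a gate of the old tree, which is impossible.

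So the innermost gate of the new tree lies in $Z$. The surgery is therefore at most $|Z|4^{|Z|}$-to-one, and
$$\tfrac12\le(1+|Z|4^{|Z|})\,P(\text{a gate exists}).\qquad∎$$

**Lemma 12.** Under $\nu_D$, condition on the existence of a gate, on the outermost gate $z$, on $\mathcal C=\mathcal C_z$, and on the thresholds off $\mathcal C$. Then $\Theta_Q$ is determined. The thresholds on $\mathcal C$ have law $\nu_{\mathcal C}$, where the sink edges of $\mathcal C$ are its edges to $z$.

*Proof.* Replace the thresholds on $\mathcal C$ by any others for which $\mathcal C$ burns from $z$. Since $\mathcal C$ is interior to $\mathcal B_z$, a fire from outside $\mathcal B_z$ can still enter only at $z$. Once $z$ burns, all of $\mathcal C$ burns, in both configurations.

So any fire that starts outside $\mathcal B_z\setminus\{z\}$, and is allowed to burn $\mathcal C$, has the same final set as before. It follows that recurrence, $\Theta_Q$, $\mathcal B_z$ and $\mathcal C_z$ are unchanged. For $z'\notin\mathcal B_z$, the set $\mathcal B_{z'}$ is unchanged, and so is $\mathcal C_{z'}$ when $z\in\mathcal B_{z'}$. Hence $z$ remains the outermost gate. ∎

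## 6. Removing the small-scale variance

Let $K$ be a large power of 2. Let $\ell\ge16$ be a power of 2 with $\log\ell\le(\log K)^3$. For a block $q$ tiled by blocks $q'$ of side $\ell$, put
$$X_q=\sum_{q'}F_{q'}.$$

**Proposition 13.** If $q$ has side $K\ell$ and depth at least $K\ell/2$, then $E_DX_q^2\le C(K\ell)^2\log K$.

*Proof.* Put $v(\ell)=\ell^{-2}E_\nu F_{q'}^2$. We first show that if $q$ has side $\lambda\le K\ell$ and depth at least $\max(\lambda/2,\sqrt K\ell)$ in any domain $D$, then
$$|E_DX_q^2-\lambda^2v(\ell)|\le C\lambda^2\log K.\tag{4}$$
By Lemma 7, (2) and Cauchy–Schwarz, each diagonal term $E_DF_{q'}^2$ differs from $\ell^2v(\ell)$ by at most $CK^{-c}\ell^2\log\ell\le\ell^2$.

By Lemma 5, the off-diagonal terms are $\hat E_D\hat J_{q'}\hat J_{q''}$. By Lemma 8(c), their total is bounded by $C\sum|y-y'|^{-2}$, summed over cells in different tiles. This is $O(\lambda^2\log K)$, which proves (4).

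It remains to show $v(\ell)\le C\log K$. Let $Q$ have side $K\ell$, inside a large wired box $D$. The responses of the tiles determine $\Theta_Q$, so $F_Q=E_D[X_Q\mid\Theta_Q]$. Thus
$$E_DF_Q^2=E_DX_Q^2-E_D\operatorname{Var}(X_Q\mid\Theta_Q).\tag{5}$$

Let $q$ be the concentric block of side $\lambda=\varepsilon K\ell$. On the event that a gate exists, condition as in Lemma 12, and then also on the thresholds in $\mathcal C\setminus q$. This determines $\Theta_Q$ and $X_Q-X_q$. The block $q$ has depth at least $\lambda$ in $\mathcal C$. By (1), $X_q$ and $J_q$ have the same conditional mean given the thresholds off $q$. So (4) and Lemma 10, applied in the domain $\mathcal C$, give
$$E_{\mathcal C}\operatorname{Var}(X_q\mid\text{thresholds off }q)\ge\lambda^2\big(v(\ell)-C\log K\big)_+ .$$

Further conditioning can only decrease the mean conditional variance. Use Lemma 11 and (4) in (5), and let $D\uparrow\mathbb Z^2$. We obtain
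$$v(K\ell)\le(1-\theta\varepsilon^2)\,v(\ell)+C\log K .$$
For $\ell\le16K$, (2) gives $v(\ell)\le C\log K$. Iterating proves this bound throughout the stated range. ∎

## 7. Waves

Let $V=B(r^2)$ and $V^*=V\setminus\{0\}$, both wired, and put $\pi=\nu_{V^*}$. For a recurrent configuration $\zeta$ on $V^*$, light only the sink edges leading to $0$. Let $W(\zeta)$ consist of $0$ and the sites that burn.

Define $T\zeta$ by toppling $W$ once. At a site in $W$, the threshold increases by the number of its edges leaving $W$. At a site outside $W$, the threshold decreases by the number of its edges into $W$. We also allow some sites to carry arrows, which $T$ leaves unchanged.

**Lemma 14.** For any fixed arrows on any set of sites, $T$ permutes the recurrent configurations.

*Proof.* The definition of $W$ shows that the new thresholds lie in $\{1,2,3,4\}$. It also shows that a site carrying an arrow is in $W$ exactly when its arrow points into $W$.

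In $T\zeta$, light only the outer sink edges. The complement of $W$ burns in the order in which it burnt after $W$ in $\zeta$. No site of $W$ burns, because its edges leaving $W$ do not satisfy its rule. Now light the edges to $0$. Then $W$ burns in its original order.

So $T\zeta$ is recurrent, and it determines $W$ and hence $\zeta$. An injection of a finite set into itself is a bijection. ∎

**Proposition 15.** For disjoint blocks $Q,Q'$ of depth at least 2 in $V^*$,
$$E_\pi\big[(F_Q\circ T-F_Q)(F_{Q'}\circ T-F_{Q'})\big]=0.$$

*Proof.* Let $g$ be any function of the thresholds off $Q$. We claim that
$$E_\pi[F_Q\cdot(g\circ T)]=E_\pi[F_Q\,g].\tag{6}$$
The value of $g\circ T$ depends only on the thresholds off $Q$ and on the part of $W$ outside the interior of $Q$. By (R) and $F_Q\simeq\hat J_Q$, we may replace the thresholds on $Q$ by arrows, and $F_Q$ by $\hat J_Q$, on both sides of (6). For each fixed choice of arrows, Lemma 14 shows that $g\circ T$ and $g$ have the same sum over recurrent configurations. This proves (6).

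Now expand the product. By (6) and the invariance of $\pi$, each of the four expectations equals $E_\pi[F_QF_{Q'}]$. ∎

Let $q$ be as in Proposition 13, with $D=V^*$. The map $T$ changes the thresholds of a tile only if $W$ contains some, but not all, of the sites in or next to that tile. By Lemma 3, $W$ has the law of the set of sites whose tree path ends at $0$. So by (T2)(i), a given tile changes with probability at most $CK^{-c}$. Proposition 15, Cauchy–Schwarz and (2) give
$$E_\pi(X_q\circ T-X_q)^2\le C(K\ell)^2K^{-c}\log r.\tag{7}$$

We recall the link with avalanches [IKP; BHJ, §2]. Sample $\nu_V$, and let $\zeta$ be the restriction to $V^*$, which is recurrent. If the origin topples $N$ times, the avalanche consists of the waves $W(\zeta),\dots,W(T^{N-1}\zeta)$. By Dhar's formula [D], the mean number of topplings at $x$ is $G_V(0,x)$. In particular,
$$E_VN=G_0:=G_V(0,0)\le C\log r.$$

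By the matrix-tree theorem, $V^*$ has $G_0$ times as many recurrent configurations as $V$. If $N\ge1$, the height at $0$ is 3, so $\zeta$ determines the sample. Hence for every event $\mathcal E$ and every $t\ge0$,
$$\nu_V(N\ge1,\ T^t\zeta\in\mathcal E)\le G_0\,\pi(\mathcal E).\tag{8}$$

## 8. Proof of Theorem 1

Let $A$ be a large integer, fixed in Step 1, and let $r$ be large. Put
$$n=\Big\lfloor\sqrt{\tfrac{\log_4r}{4(A+5)}}\Big\rfloor,\qquad K=4^n,\qquad r_i=K^{(A+5)i}\quad(0\le i\le n).$$
Then $r_n\le r^{1/4}$ and $\log r\le(\log K)^3$. Let $q(\lambda)=[\lambda,2\lambda)\times[0,\lambda)$, tiled by blocks of side $\lambda/K$. For $0\le i<n$ define
$$f_i=\frac1{An}\sum_{\lambda}\frac{X_{q(\lambda)}}{\lambda},\qquad\text{summed over }\lambda=K^2r_i4^m,\ \ 0\le m<An .$$
These blocks lie well inside the annulus $\mathcal A_i=\{Kr_i<\|x\|\le r_{i+1}/K\}$. Put
$$\mu=\frac{b_0}{16^2}\int_{[1,2]\times[0,1]}\frac{x_1}{2\pi|x|^2}\,dx\ \ne 0 .$$

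**Step 1: one annulus.** Suppose a domain $D$ contains $\mathcal A_i$, with all sink edges on the inner side ($\iota=1$) or all on the outer side ($\iota=0$). Lemmas 5, 6(b) and 8(a) give $E_Df_i=\iota\mu+o(1)$ as $r\to\infty$.

By Proposition 13, each term $X_{q(\lambda)}/\lambda$ has variance at most $Cn$, with $C$ independent of $A$. For $\lambda<\lambda'$, Lemma 5 shows that the covariance of two terms is
$$\frac1{\lambda\lambda'}\sum_{y\in q(\lambda),\ y'\in q(\lambda')}\mathrm{Cov}(\hat J_y,\hat J_{y'}).$$
The two maxima in Lemma 8(b) are $O(1/\lambda)$ and $O(1/\lambda')$, by Lemma 6(a). So this covariance is bounded.

One of the two blocks lies on the sink side of the other. By Lemma 6(b), the covariance therefore tends to zero as $\lambda'/\lambda$ and $K$ tend to infinity. It follows that $\operatorname{Var}f_i\le C/A+o(1)$, uniformly in $D$ and $i$. Fix $A$ large enough that, for large $r$,
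$$\nu_D\big(|f_i-\iota\mu|>|\mu|/3\big)\le1/64.\tag{9}$$

**Step 2: many annuli.** Let $\mathcal E_\iota$ be the event that $|f_i-\iota\mu|>|\mu|/3$ for at least $n/3$ indices $i$. We show that
$$\nu_V(\mathcal E_0)\le Ce^{-cn},\qquad \pi\big(\mathcal E_1,\ W\not\subset B(r)\big)\le Ce^{-cn}.\tag{10}$$

For the first bound, burn in phases, successively allowing the sets
$$V\setminus B(r_n),\quad V\setminus B(r_{n-1}),\quad\dots,\quad V\setminus B(r_0).$$
For $i<n$, let $D_i$ be the set burnt in the phase $V\setminus B(r_i)$. By Lemma 4, given these sets, the configurations on them are independent with laws $\nu_{D_i}$. The threshold shifts occur only at their boundaries. The sink edges of $D_i$ lie on the boundary of $B(r_{i+1})$.

By (T2)(ii), every $D_i$ contains $\mathcal A_i$, except with probability $CnK^{-c}$. When this holds, (9) bounds the conditional probability of $\mathcal E_0$ by $2^n64^{-n/3}=2^{-n}$.

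For the second bound, first note that
$$\pi\big(W\not\subset B(r),\ W\not\supset B(r^{1/2})\big)\le Cr^{-c}.$$
Indeed, identifying $0$ with the sink stochastically decreases the tree [LP, Ch. 10]. So the tree of $V^*$ can be coupled to lie inside the tree of $V$. On the displayed event, the latter contains two disjoint paths from $B(r^{1/2})$ to the outside of $B(r)$. If they are not joined inside $B(r^{3/4})$, then (T2)(i) fails. If they are, a tree path with both ends outside $B(r)$ meets $B(r^{3/4})$, so (T2)(ii) fails.

Now condition on a value of $W$ containing $B(r^{1/2})$. As in Lemma 4, the configuration on $W\setminus\{0\}$ is uniform recurrent, with sink edges the edges to $0$. Burn it in phases, successively allowing $B(r_0),\dots,B(r_n)$. Let $D_i$ be the set burnt in the phase $B(r_{i+1})$. Its sink edges lead into $B(r_i)$.

By (T2)(i) for the graph induced on $W$, every $D_i$ contains $\mathcal A_i$, except with probability $CnK^{-c}$. Conditional independence and (9) now prove the second bound in (10).

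**Step 3: the statistics move slowly.** For an integer $\tau\ge1$, let $\mathcal E_*$ be the event that $|f_i\circ T-f_i|\ge|\mu|/(3\tau)$ for some $i$. By (7) and the triangle inequality in $L^2$,
$$\pi(\mathcal E_*)\le Cn\tau^2K^{-c}\log r\le C\tau^2e^{-cn}.\tag{11}$$

**Step 4: conclusion.** Suppose $R>r$ and $N\le\tau$. Then $W(T^t\zeta)\not\subset B(r)$ for some $t<\tau$. If $\zeta\notin\mathcal E_0$ and $T^t\zeta\notin\mathcal E_1$, some index $i$ satisfies both
$$|f_i(\zeta)|\le|\mu|/3\qquad\text{and}\qquad|f_i(T^t\zeta)-\mu|\le|\mu|/3.$$
In that case $T^s\zeta\in\mathcal E_*$ for some $s<t$. Markov's inequality for $N$, together with (8), (10) and (11), gives
$$\nu_V(R>r)\le \frac{G_0}{\tau}+CG_0\,\tau^3e^{-c_1n}$$
for some $c_1>0$. Choose $\tau=\lceil e^{c_1n/4}\rceil$. Since $G_0\le Cn^2$, the right side is at most $Ce^{-c\sqrt{\log r}}$.

The events $\{R>r\}$ and $\{R\le r,\ S>t\}$ depend only on the heights in $B(r+1)$. By Lemma 7, replacing $\nu_V$ by $\nu$ changes their probabilities by at most $Cr^{-c}$. This proves the bound on $R$.

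Finally, Dhar's formula gives $\nu_V(R\le r,\ S>t)\le(2r+1)^2G_0/t$. Taking $r=\lfloor t^{1/4}\rfloor$ proves the bound on $S$. ∎

**Proof of Corollary 2.** Measure $R$ from the site of addition. That site has depth at least $M^{1/2}$, except with probability $CM^{-1/2}$. By Lemma 7 and Theorem 1,
$$P(R>M^{1/4})\le Ce^{-c\sqrt{\log M}}.$$
Losing a grain requires a boundary site to topple, which gives the first claim.

Dhar's formula gives $E[S]\asymp M^2$ and $E[S;\,R\le M^{1/4}]\le CM^{1/2}\log M$. For large $M$, Cauchy–Schwarz then gives
$$cM^4\le E[S;\,R>M^{1/4}]^2\le E[S^2]\,P(R>M^{1/4}).\qquad∎$$
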